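\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{exam}{Example}
\newtheorem{quest}{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\def\qed{~\vrule height8pt width 5pt depth -1pt\medskip}
\def\Ext{\operatorname{Ext}}
\def\Tor{\operatorname{Tor}}
\def\Hom{\operatorname{Hom}}
\def\gk{\operatorname{gk}}
\def\m{\mathfrak{m}}

\begin{document}

\begin{center}
{\bf \large Auslander regular Cohen--Macaulay graded algebras\\ are strongly Noetherian}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $A$ be a Noetherian connected graded algebra over a field $k$, and suppose that $A$ is Auslander regular and Cohen--Macaulay. We prove that $A\otimes_k C$ is Noetherian for every commutative Noetherian $k$-algebra $C$. We also prove that the two homological hypotheses hold for every Noetherian Artin--Schelter regular domain of global and Gelfand--Kirillov dimension four. It follows that all of these algebras have projective Hilbert schemes and satisfy uniform bounds on syzygies.
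\end{abstract}

\section{Introduction}

Fix a field $k$. In this paper Noetherian means left and right Noetherian. A $k$-algebra is \emph{stably Noetherian} if its tensor product with every field extension of $k$ is Noetherian. It is \emph{strongly Noetherian} if its tensor product with every commutative Noetherian $k$-algebra is Noetherian.

For Noetherian algebras the first property is often automatic. De Jong \cite[Theorem 5.1]{ASZ} proved it for locally finite graded algebras over algebraically closed fields. Bell \cite{Be} proved it for countably generated algebras over uncountable algebraically closed fields, and Rogalski \cite{R2} for connected graded algebras of finite global dimension over any field. The second property is the one needed in noncommutative geometry, since it gives generic flatness \cite{ASZ} and projective Hilbert schemes \cite{AZ}. It can fail for Noetherian connected graded algebras over $\mathbb C$ \cite{R1}, even in finite global dimension (see \S5).

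A Noetherian connected graded algebra $A$ of global dimension $d<\infty$ is \emph{Artin--Schelter regular} if $\Ext^i_A(k,A)$ vanishes for $i\ne d$ and is one-dimensional for $i=d$. These algebras are the coordinate rings of noncommutative projective spaces, and it is an open problem whether they are strongly Noetherian; compare the introduction of \cite{R2}. The known families have been handled using Ore extensions, twisted homogeneous coordinate rings and normal elements. The following criterion is typical.

\begin{thm} (Artin, Small and Zhang \cite[\S4]{ASZ})
Let $A$ be a Noetherian connected graded algebra. If every graded prime factor ring of $A$ other than $k$ has a nonzero homogeneous normal element of positive degree, then $A$ is strongly Noetherian.
\end{thm}

Such arguments need information about two-sided ideals, which is not available for a general regular algebra. Our main result uses only two standard homological conditions, whose definitions are recalled in \S2.

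\begin{thm}\label{thm: main}
Let $A$ be a Noetherian connected graded algebra over an arbitrary field. If $A$ is Auslander regular and Cohen--Macaulay, then $A$ is strongly Noetherian.
\end{thm}

Every Noetherian Artin--Schelter regular algebra is expected to satisfy these two conditions, and this is known in dimension at most three \cite{ATV,Le}. We prove the next case. In dimension five and higher we have not been able to remove the conditions.

\begin{thm}\label{thm: four}
Let $A$ be a Noetherian Artin--Schelter regular domain whose global dimension and Gelfand--Kirillov dimension are both $4$. Then $A$ is Auslander regular and Cohen--Macaulay, and hence strongly Noetherian.
\end{thm}

For algebras generated in degree one, the assumption that $A$ is a domain follows from the others \cite[Theorem 3.9]{ATV}. Thus Theorem \ref{thm: four} covers every Noetherian quantum $\mathbb P^3$. The two theorems have the following consequence.

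\begin{cor}\label{cor: main}
Let $A$ be as in Theorem \ref{thm: main} or Theorem \ref{thm: four}.
\begin{enumerate}
\item[(i)] For fixed finitely generated graded free modules $F_1$ and $F_0$, only finitely many tables of graded Betti numbers occur among the cokernels of degree zero maps $F_1\to F_0$.
\item[(ii)] For a finitely generated graded module $P$ and a function $h$, the flat families of graded quotients of $P$ with Hilbert function $h$ are parametrized by a projective $k$-scheme.
\end{enumerate}
\end{cor}

The closest earlier result under these homological hypotheses appears to be that of Shelton and Vancliff \cite{SV}, who constructed schemes of linear modules over quadratic algebras.

In \S2 we collect the facts on Hilbert series and duality that we use. Theorem \ref{thm: main} is proved in \S3. The main point is to show that, in a family of $A$-modules over affine $s$-space, the dimension of the fibres cannot be too large on a Zariski dense set. If it were, we could choose on the order of $\delta^s$ bad points cut out by polynomials of degree $\delta$. A B\'ezout inequality for modules allows only on the order of $\delta^{s-1}$ such points, a contradiction for large $\delta$. We apply this bound to the Ext modules of a family and dualize to obtain generic flatness. The inequality is modelled on the refined B\'ezout theorem of commutative geometry \cite[\S12.3]{Fu}, and the comparison of the two counts is an instance of the polynomial method. In \S4 we prove Theorem \ref{thm: four}, building on the Hilbert series arguments of \cite{ATV}. In \S5 we give an example showing that finite global dimension is not enough.

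\section{Background on dimension and duality}

Throughout this section $B$ is a Noetherian connected graded algebra of finite global dimension. Modules are finitely generated and graded unless we say otherwise, and every statement applies on both sides. Shifts are defined by $M(n)_i=M_{n+i}$.

A finite free resolution shows that the Hilbert series of a module $M$ has the form $H_M(t)=q_M(t)H_B(t)$ with $q_M\in\mathbb Z[t^{\pm1}]$, and that $1/H_B(t)$ is a polynomial. The roots of this polynomial are roots of unity, and the Gelfand--Kirillov dimension $\gk M$ is the order of the pole of $H_M$ at $t=1$; see \cite{SZ} and \cite[\S2]{ATV}. We put $\gk 0=-\infty$. If $\gk M\le m$, we set
\[
e_m(M)=\lim_{t\to1}\,(1-t)^mH_M(t).
\]
This number is additive on exact sequences, and it is positive exactly when $\gk M=m$. In that case we call it the \emph{multiplicity} $e(M)$.

\begin{rem}\label{rem: mult}
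The multiplicity of a nonzero module is a positive integer multiple of $e(B)$. If a central homogeneous element $f$ of degree $\delta>0$ acts injectively on $M\neq0$, then $\gk M/fM=\gk M-1$ and $e(M/fM)=\delta e(M)$.
\end{rem}

A nonzero module is \emph{pure} if all of its nonzero submodules have the same dimension. Filtering by dimension shows that every module has a finite filtration with pure factors.

Write $E^jM=\Ext^j_B(M,B)$, and let $j(M)$ be the least $j$ with $E^jM\neq0$. The algebra $B$ is \emph{Auslander regular} if $j(N)\ge j$ for every submodule $N$ of every $E^jM$. It is \emph{Cohen--Macaulay} if $j(M)+\gk M=\gk B$ for all $M\ne0$. It makes no difference that we impose these conditions only on graded modules; see \cite{Bj,Le}.

For a bounded complex $F$ of finitely generated graded free modules with dual $F^*$, there is a spectral sequence
\begin{equation}\label{eq: ss}
E_2^{p,q}=E^p\big(H^q(F^*)\big)\ \Longrightarrow\ H_{q-p}(F),
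\end{equation}
in which $d_r$ goes from $(p,q)$ to $(p+r,q+r-1)$. When $F$ resolves $M$, we have $E_2^{p,q}=E^pE^qM$. The terms $E_\infty^{p,q}$ then vanish for $p\neq q$, and the diagonal terms are the factors of a filtration of $M$.

\begin{rem}\label{rem: char}
Let $d=\gk B$. Then $B$ is Auslander regular and Cohen--Macaulay if and only if every module $M$ satisfies
\begin{gather}
\gk E^jM\le d-j\quad\mbox{for all }j,\label{eq: A}\\
E^jM=0\quad\mbox{for }j<d-\gk M.\label{eq: B}
\end{gather}
\end{rem}

Necessity is immediate. Conversely, (\ref{eq: A}) and (\ref{eq: B}) give the Auslander condition, and (\ref{eq: B}) gives $j(M)\ge d-\gk M$. The reverse inequality follows from (\ref{eq: A}), since $M$ is filtered by subquotients of the modules $E^pE^pM$ with $p\ge j(M)$.

The next two facts are standard consequences of (\ref{eq: ss}); see \cite{Bj} and \cite[\S2]{Le}.

\begin{rem}\label{rem: pure}
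Let $B$ be Auslander regular and Cohen--Macaulay, let $M\neq0$, and let $j=j(M)$. Then $E^jM$ is pure, of the same dimension as $M$. If $M$ is pure, the natural map $M\to E^jE^jM$ is injective and its cokernel has smaller dimension than $M$.
\end{rem}

We also need Rogalski's theorem \cite{R2} that $B\otimes_kK$ is Noetherian for every field extension $K$ of $k$.

\begin{rem}\label{rem: ext}
If $B$ is Auslander regular and Cohen--Macaulay, then so are $B[x]$, with $\deg x=1$, and $B\otimes_k\bar k$.
\end{rem}

For $B[x]$ this is \cite[Theorem 5.10]{Le}. A module over $B\otimes_k\bar k$ is extended from a module $M$ over $B_L=B\otimes_kL$ for some finite extension $L$ of $k$. Since $L\cong\Hom_k(L,k)$, we have $\Ext^j_{B_L}(M,B_L)\cong\Ext^j_B(M,B)$. Hence (\ref{eq: A}) and (\ref{eq: B}) pass to $B\otimes_k\bar k$.

\section{Algebras over commutative base rings}

In this section $A$ satisfies the hypotheses of Theorem \ref{thm: main}, and $d=\gk A$. Until Proposition \ref{prop: flat} we assume that $k$ is algebraically closed.

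Let $s\ge1$, let $C=k[x_1,\ldots,x_s]$, and grade the Noetherian ring $R=A\otimes_kC$ by placing $C$ in degree zero. For $c\in k^s$, let $\m_c$ be the corresponding maximal ideal of $C$.

\begin{defn}
The \emph{fibre} of an $R$-module $M$ at $c$ is the $A$-module $M|_c=M/\m_cM$. We write $\gk_cM=\gk(M|_c)$.
\end{defn}

\begin{lem}\label{lem: exact}
If $0\to M'\to M\to M''\to0$ is an exact sequence of $R$-modules, then $\gk_cM=\max(\gk_cM',\gk_cM'')$.
\end{lem}
{\bf Proof.} Taking fibres is right exact, so we only need to show that $\gk_cM'\le\gk_cM$. The ideal $\m_cR$ is generated by central elements, so the Artin--Rees lemma gives $M'\cap\m_c^aM\subseteq\m_cM'$ for some $a$. Thus $M'|_c$ is a subquotient of $M/\m_c^aM$. The latter module has a finite filtration whose factors are quotients of $M|_c$. \qed

To have multiplicities available we homogenize. Let $S=A[x_0,\ldots,x_s]$, bigraded by the degree in $A$ and the degree in the $x_i$. Dimensions and multiplicities of $S$-modules are computed using the total degree. By Remark \ref{rem: ext}, $S$ is Auslander regular and Cohen--Macaulay, and $\gk S=d+s+1$.

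For a bigraded $S$-module $N$, put $N^\circ=N/(x_0-1)N$. This is an exact functor to graded $R$-modules. Every $R$-module has the form $N^\circ$, as one sees by homogenizing a presentation matrix. We write $\gk_cN$ for $\gk_cN^\circ$. We have
\begin{equation}\label{eq: drop}
\gk_cN\le\gk N-1.
\end{equation}
To see this, let $V=N^\circ|_c$, and let $x_i$ act on $V[x_0^{\pm1}]$ as $c_ix_0$ for $i\ge1$. Send an element $v\in N$ of $x$-degree $n$ to $\bar vx_0^n$. This defines an $S$-module map $N\to V[x_0^{\pm1}]$ whose image contains $x_0^aV[x_0]$ for large $a$, and (\ref{eq: drop}) follows.

By a \emph{form} we mean a homogeneous element of $k[x_0,\ldots,x_s]$. The next lemma lets us cut a pure module by a form without creating components of small dimension.

\begin{lem}\label{lem: cut}
Let $N$ be a pure bigraded $S$-module of dimension $m$, and let $f$ be a form of degree $\delta>0$ acting injectively on $N$. There is a pure bigraded module $N_1$ of dimension $m-1$ such that $e(N_1)=\delta e(N)$ and $\gk_cN_1\ge\gk_cN$ whenever $f(1,c)=0$.
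\end{lem}
{\bf Proof.} Let $j=j(N)$, $L=E^jN$ and $N'=E^jL$, and put $N_1=N'/fN'$. By Remark \ref{rem: pure}, $L$ and $N'$ have dimension $m$, the module $N$ embeds in $N'$, and $e(N')=e(N)$.

Since $N/fN$ has dimension $m-1$, we have $E^j(N/fN)=0$. The long exact sequence for Ext then shows that $f$ acts injectively on $L$. Hence $j(L/fL)=j+1$, and up to shifts there is an exact sequence
\[
0\to N'\stackrel{f}{\longrightarrow}N'\to E^{j+1}(L/fL).
\]
The last module is pure of dimension $m-1$, so the same is true of $N_1$. Remark \ref{rem: mult} gives $e(N_1)=\delta e(N)$. If $f(1,c)=0$, then $N_1^\circ$ and $(N')^\circ$ have the same fibre at $c$, and $\gk_cN'\ge\gk_cN$ by Lemma \ref{lem: exact}. \qed

We can now prove the B\'ezout inequality.

\begin{lem}\label{lem: bezout}
Let $Z\subseteq k^s$ be a finite set which is the common zero set of some polynomials of degree at most $\delta$, where $\delta\ge1$. Let $N$ be a pure bigraded $S$-module of dimension $m$, and let $u\ge0$ be an integer. Then
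\[
\#\{c\in Z:\gk_cN\ge u\}\ \le\ \frac{e(N)}{e(S)}\,\delta^{m-u-1}.
\]
\end{lem}
{\bf Proof.} If $m\le u$, the set is empty by (\ref{eq: drop}). We assume that $m>u$, and use induction first on $m$ and then on the positive integer $e(N)/e(S)$.

Suppose that some form $f$ acts on $N$ neither injectively nor as zero, and let $N'$ be its kernel. Both $N'$ and $N/N'$ are pure of dimension $m$, the second because it is a shift of $fN$. Their multiplicities add up to $e(N)$. The result follows from Lemma \ref{lem: exact} and the inductive hypothesis.

We may therefore assume that every form acts injectively or as zero. The annihilator $\mathfrak p$ of $N$ in $k[x_0,\ldots,x_s]$ is then a homogeneous prime ideal. Homogenize the equations of $Z$ to forms $f_1,\ldots,f_r$ of degree $\delta$.

If some $f_i$ is not in $\mathfrak p$, apply Lemma \ref{lem: cut} to it. Since $f_i(1,c)=0$ for all $c\in Z$, the set to be counted is contained in the corresponding set for $N_1$. By induction the latter has at most $\delta e(N)\delta^{m-u-2}/e(S)$ elements, as required.

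Otherwise all of the $f_i$ lie in $\mathfrak p$. The set of $c\in k^s$ such that $\mathfrak p$ vanishes at $(1,c)$ is then contained in $Z$. It is also empty or irreducible, so it has at most one point. The fibres of $N^\circ$ at all other points are zero. Thus the left side of the inequality is at most $1$, while the right side is at least $1$. \qed

\begin{prop}\label{prop: dense}
Let $u\ge0$ be an integer, and let $N$ be a bigraded $S$-module with $\gk N\le u+s$. Then $\Sigma=\{c\in k^s:\gk_cN\ge u\}$ is not Zariski dense.
\end{prop}
{\bf Proof.} By Lemma \ref{lem: exact} we may assume that $N$ is pure. Suppose that $\Sigma$ is dense. Let $\delta\geq1$, and let $W\subseteq C$ be the space of polynomials of degree less than $\delta$. Evaluations at points of $\Sigma$ span the dual of $W$. Hence there is a subset $Z\subseteq\Sigma$ for which the evaluation map $W\to k^Z$ is bijective.

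For each monomial $\mu$ of degree $\delta$, choose $g_\mu\in W$ agreeing with $\mu$ on $Z$. Let $J$ be the ideal generated by the polynomials $\mu-g_\mu$. The ring $C/J$ is spanned by $W$, so $J$ has at most $\dim_kW=|Z|$ zeros. Its zero set is therefore exactly $Z$. Lemma \ref{lem: bezout} now gives
\[
\binom{\delta-1+s}{s}=|Z|\le\frac{e(N)}{e(S)}\,\delta^{s-1}.
\]
The left side is a polynomial of degree $s$ in $\delta$, so this fails for large $\delta$. \qed

From here on $k$ is arbitrary, and $C$ need not be a polynomial ring. We always grade $A\otimes_kC$ with $C$ in degree zero.

\begin{prop}\label{prop: flat}
Let $C$ be a finitely generated commutative $k$-algebra which is a domain, and let $M$ be a finitely generated graded $A\otimes_kC$-module. There is a nonzero $f\in C$ such that $M_f$ is flat over $C_f$.
\end{prop}
{\bf Proof.} Suppose first that $k$ is algebraically closed and $C=k[x_1,\ldots,x_s]$, where we may take $s\ge1$. Choose a bigraded $S$-module $N$ with $N^\circ=M$, and a finite bigraded free resolution $F$ of $N$. The cohomology modules of $F^*$ are $N^j=\Ext^j_S(N,S)$, and
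\[
\gk N^j\le d+s+1-j
\]
by (\ref{eq: A}) for $S$. Apply Proposition \ref{prop: dense} to each of the finitely many nonzero $N^j$, with $u=\max(d-j+1,0)$. We obtain a nonzero $f\in C$ such that
\begin{equation}\label{eq: fibres}
\gk_cN^j\le d-j\qquad\mbox{for all $j$, whenever }f(c)\ne0.
\end{equation}

Fix $c$ with $f(c)\neq0$, and consider the complex of free $A$-modules $G=F^\circ|_c$. Since $F^\circ$ is a resolution of $M$ by free $C$-modules, we have
\[
H_i(G)=\Tor_i^C(M,C/\m_c).
\]
The dual complex $G^*$ equals $(F^*)^\circ\otimes_CC/\m_c$. By the K\"unneth spectral sequence, $H^j(G^*)$ has a finite filtration whose factors are subquotients of the modules
\[
T_i=\Tor_i^C\big((N^{j+i})^\circ,C/\m_c\big),\qquad i\ge0.
\]
The Koszul complex shows that $T_i$ is a subquotient of a finite direct sum of copies of $(N^{j+i})^\circ$. Moreover $T_i$ is killed by $\m_c$, so it is its own fibre at $c$. Lemma \ref{lem: exact} and (\ref{eq: fibres}) give $\gk T_i\le d-j-i$. Consequently
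\[
\gk H^j(G^*)\le d-j\qquad\mbox{for all }j.
\]
By (\ref{eq: B}), $E^p(H^j(G^*))=0$ for $p<j$. The spectral sequence (\ref{eq: ss}) now shows that $H_i(G)=0$ for $i>0$.

Each component $M_n$ is a finitely generated $C$-module, and we have shown that $\Tor_1^C(M_n,C/\m_c)=0$ whenever $f(c)\neq0$. Hence $(M_n)_f$ is projective over $C_f$ for every $n$. This proves the first case.

Next let $k$ be arbitrary, with $C$ still a polynomial ring. By Remark \ref{rem: ext}, the first case applies to $M\otimes_k\bar k$. The polynomial it provides divides a nonzero element of $C$, and flatness descends from $\bar k$ to $k$.

In general, choose a polynomial subring $P\subseteq C$ over which $C$ is finite. Then $M$ is finitely generated over $A\otimes_kP$. The regular locus of $C$ is open and nonempty, and every nonzero element of $C$ divides a nonzero element of $P$. So we may choose a nonzero $f\in P$ such that $C_f$ is regular and $M_f$ is flat over $P_f$. At a maximal ideal of $C_f$, a regular system of parameters of the corresponding localization of $P$ is a regular sequence on the localization of $M_n$, if the latter is nonzero. That localization thus has maximal depth over a regular local ring, and it is free by the Auslander--Buchsbaum formula. \qed

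\noindent
{\bf Proof of Theorem \ref{thm: main}.} By symmetry it suffices to treat left ideals. Suppose that $C$ is a commutative Noetherian $k$-algebra and that $B=A\otimes_kC$ is not left Noetherian. After passing to a factor ring of $C$, we may assume that $B/fB$ is left Noetherian for every nonzero $f\in C$. Then $C$ is a domain. Indeed, if $fg=0$ with $f$ and $g$ nonzero, then $fB$ is a cyclic $B/gB$-module, so both $fB$ and $B/fB$ are Noetherian.

Let $K$ be the field of fractions of $C$. Since $B$ is $\mathbb N$-graded, it has a graded left ideal $I$ which is not finitely generated. The ring $A\otimes_kK$ is Noetherian, so there is a finitely generated graded left ideal $I_0\subseteq I$ with $KI_0=KI$. Then $I/I_0$ lies in the $C$-torsion submodule $\Gamma$ of $M=B/I_0$. We will obtain a contradiction by showing that $\Gamma$ is Noetherian.

The generators of $I_0$ lie in $A\otimes_kC_0$ for some finitely generated subalgebra $C_0$ of $C$. Hence $M=M^{(0)}\otimes_{C_0}C$ for a cyclic graded $A\otimes_kC_0$-module $M^{(0)}$. By Proposition \ref{prop: flat} and base change, $M_f$ is flat over $C_f$ for some nonzero $f\in C_0$. Thus every element of $\Gamma$ is killed by a power of $f$.

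Since $M/\Gamma$ is torsion-free, $\Gamma/f\Gamma$ embeds in the Noetherian module $M/fM$. So $\Gamma=\Gamma'+f\Gamma$ for a finitely generated graded submodule $\Gamma'$. Each $\Gamma_n$ is a finitely generated $C$-module and is therefore killed by a power of $f$. It follows that $\Gamma_n=\Gamma'_n$ for all $n$. Hence $\Gamma$ is a finitely generated module over $B/f^aB$ for some $a$, and this ring is left Noetherian. \qed

\noindent
{\bf Proof of Corollary \ref{cor: main}.} In view of Theorem \ref{thm: four}, proved in the next section, we may assume that $A$ is as in Theorem \ref{thm: main}.

For (i), let $C$ be the coordinate ring of the finite-dimensional space of degree zero maps $F_1\to F_0$, and let $M$ be the cokernel of the universal map over $A\otimes_kC$. By Proposition \ref{prop: flat} and Noetherian induction, ${\rm Spec}(C)$ is a finite union of locally closed affine subschemes ${\rm Spec}(C_i)$ such that $M\otimes_CC_i$ is flat over $C_i$. Resolve $M\otimes_CC_i$ by finitely generated graded free $A\otimes_kC_i$-modules. By flatness, this specializes to a free resolution at every point. The minimal resolution at that point is a direct summand, of length at most the global dimension of $A$. This leaves finitely many possibilities for its terms.

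Artin and Zhang \cite[Theorem E4.3]{AZ} proved (ii) for all strongly Noetherian connected graded algebras, so (ii) follows from Theorem \ref{thm: main}. \qed

\section{Algebras of dimension four}

Let $A$ be as in Theorem \ref{thm: four}. We will verify (\ref{eq: A}) and (\ref{eq: B}) with $d=4$. We begin with three standard observations; compare \cite[\S2]{ATV}.

First, $A$ is an Ore domain. A module $M$ is torsion if and only if $\gk M\le3$, and this holds if and only if $E^0M=0$. The modules $E^iM$ are torsion for $i>0$, and every torsion-free module embeds in a free module.

Second, let $\m=A_{\ge1}$, and define $\ell$ by $E^4k=k(\ell)$. Local duality \cite{Jo} says that $(E^{4-i}M)_{n-\ell}$ is dual to $H^i_\m(M)_{-n}$. In particular $E^4M$ is finite-dimensional. If $M$ is nonzero and finite-dimensional, then $E^iM\neq0$ exactly when $i=4$. The saturation $\widehat M=\varinjlim\Hom_A(A_{\ge n},M)$ is a graded module, not necessarily finitely generated, with no nonzero finite-dimensional submodule. It fits into an exact sequence
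\[
0\to H^0_\m(M)\to M\to\widehat M\to H^1_\m(M)\to0.
\]
Hence $\widehat M_n=M_n$ for large $n$, and
\begin{equation}\label{eq: sat}
\dim_k\widehat M_{-n}=\dim_k(E^3M)_{n-\ell}\qquad\mbox{whenever }M_{-n}=0.
\end{equation}

Third, dualizing a free resolution gives $\sum_i(-1)^iH_{E^iM}(t)=q_M(t^{-1})H_A(t)$. Since $H_A$ has a pole of even order at $1$, it follows that
\begin{equation}\label{eq: euler}
\sum_i(-1)^ie_m(E^iM)=(-1)^me_m(M)
\end{equation}
whenever $M$ and all of the $E^iM$ have dimension at most $m$.

\begin{rem}\label{rem: parity}
Suppose that $i_0$ is odd and that $E^iM$ is finite-dimensional for all $i\ne i_0$. Then $\gk M\neq2$.
\end{rem}

Indeed, if $\gk M=2$, the identity for Hilbert series gives $\gk E^{i_0}M=2$. The two sides of (\ref{eq: euler}) with $m=2$ then have opposite signs.

The proof of the next lemma adapts the classical fact that the slopes of the subsheaves of a fixed sheaf are bounded above.

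\begin{lem}\label{lem: slope}
If $M$ is pure of dimension $3$, then $\gk E^3M\le1$.
\end{lem}
{\bf Proof.} For a module $N$ with $\gk N\le3$, write the Laurent expansion at $t=1$ as
\[
H_N(t)=\frac{e_3(N)}{(1-t)^3}+\frac{\beta(N)}{(1-t)^2}+\cdots.
\]
The function $\beta$ is additive. It is nonnegative on modules of dimension at most $2$ and vanishes on finite-dimensional modules. Also $\beta(N(n))=\beta(N)+ne_3(N)$.

We claim that $\beta$ is bounded above on the submodules $N'$ of a fixed $N$. By Remark \ref{rem: mult}, $N$ has a finite filtration with the largest possible number of three-dimensional factors. By additivity it is enough to treat one factor. We may thus assume that for each $N'$, either $N'$ or $N/N'$ has dimension at most $2$. In the first case $\beta(N')\le\beta(N'')$, where $N''$ is the largest submodule of $N$ of dimension at most $2$. In the second case $\beta(N')\le\beta(N)$. This proves the claim.

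Take $M$ to be a left module. Choose a nonzero homogeneous $a\in A$ of degree $b>0$, and let $T=A/Aa$. Suppose that $0\neq v\in\widehat M_{-n}$ and $av=0$, where $n\ge0$. The module $Av\cap M$ has finite codimension in $Av$ and is nonzero. So $\gk Av=3$, and the claim bounds $\beta(Av)=\beta(Av\cap M)$ above, independently of $v$ and $n$. On the other hand $Av\cong(T/T')(n)$ for a submodule $T'$ of $T$, so
\[
\beta(Av)\ \ge\ \beta(T)-\beta(T')+n\,e(A).
\]
The claim also bounds $\beta(T')$ above. Hence $n$ is bounded.

Therefore multiplication by $a$ embeds $\widehat M_{-n}$ in $\widehat M_{-n+b}$ for all large $n$. By (\ref{eq: sat}), the Hilbert function of $E^3M$ is bounded. \qed

\begin{prop}\label{prop: upper}
Every module $M$ satisfies $\gk E^jM\le4-j$ for all $j$.
\end{prop}
{\bf Proof.} Only $j=2$ and $j=3$ remain to be treated.

We first show that a module $N$ with $E^0N=E^1N=0$ has dimension at most $2$. Otherwise its quotient $\overline N$ by its largest submodule of dimension at most $2$ is pure of dimension $3$. We have $E^0\overline N=0$ and $E^1\overline N\subseteq E^1N=0$. Lemma \ref{lem: slope} and (\ref{eq: euler}) then give $e_3(E^2\overline N)=-e_3(\overline N)<0$, which is impossible.

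Now let $U=E^3M$. Since $E^0E^2M=0$, the spectral sequence (\ref{eq: ss}) embeds $E^pU$ in $E^{p+2}E^4M$ for $p\le2$. As $E^4M$ is finite-dimensional, $E^0U=E^1U=0$ and $E^2U$ is finite-dimensional. The previous paragraph gives $\gk U\le2$, and Remark \ref{rem: parity} gives $\gk U\le1$. This settles $j=3$.

For a torsion module $M$, equation (\ref{eq: euler}) now reads
\begin{equation}\label{eq: e3}
e_3(E^1M)=e_3(M)+e_3(E^2M).
\end{equation}
Applying this also to $E^1M$, we get $e_3(E^1E^1M)\ge e_3(M)+e_3(E^2M)$. In (\ref{eq: ss}), no differential enters $E^1E^1M$. The differentials leaving it land in subquotients of $E^3E^2M$ and $E^4E^3M$, which have dimension at most $1$. What survives is a subquotient of $M$. Hence $e_3(E^1E^1M)\le e_3(M)$, and so $e_3(E^2M)=0$.

If $M$ is torsion-free, embed it in a free module $F$. Then $E^2M\cong E^3(F/M)$ has dimension at most $1$. A general module is an extension of a torsion-free module by a torsion module, so the case $j=2$ follows. \qed

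To prove (\ref{eq: B}) we need a nonvanishing statement. We obtain it by regarding the shifted tails of one module as a bounded family.

\begin{lem}\label{lem: tails}
If $\gk N=1$, then $E^3N$ is infinite-dimensional.
\end{lem}
{\bf Proof.} The Hilbert function of $N$ is bounded and satisfies a linear recurrence, so it is eventually periodic. Compute $\Tor^A(k,N_{\ge n})$ using the minimal resolution of $k$, whose generators lie in degrees between $0$ and $b$, say. For large $n$ the result vanishes in degrees less than $n$. It also vanishes in degrees at least $n+b$, where it agrees with $\Tor^A(k,N)$. Its total dimension is bounded independently of $n$.

We may therefore choose an infinite set $\mathcal N$ of positive integers, all congruent modulo the period, such that the minimal resolutions of the modules $N_{\ge n}(n)$ with $n\in\mathcal N$ have the same terms $F_i$. Let $X$ be the affine algebraic set of degree zero differentials on these terms. Let $\partial_n\in X$ be the differential in the resolution of $N_{\ge n}(n)$. For $m\ge1$, the set
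\[
X_m=\{\partial\in X:H^3(F^*,\partial^*)_{m-\ell}\neq0\}
\]
is Zariski closed, by semicontinuity of cohomology. By (\ref{eq: sat}), we have $\partial_n\in X_m$ if and only if $\widehat N_{n-m}\neq0$.

The closures of the sets $\{\partial_n:n\in\mathcal N,\ n\ge r\}$ decrease with $r$ and hence stabilize. So there is an $n_1\in\mathcal N$ such that $\partial_{n_1}$ lies in all of them. By periodicity, there are infinitely many $m\geq 1$ such that $N_{n-m}\ne0$ for all large $n\in\mathcal N$. For each such $m$, the closed set $X_m$ contains $\partial_n$ for all large $n\in\mathcal N$, and therefore contains $\partial_{n_1}$. Thus $\widehat N_{n_1-m}\neq0$ for infinitely many $m$, and (\ref{eq: sat}) completes the proof. \qed

\noindent
{\bf Proof of Theorem \ref{thm: four}.} Proposition \ref{prop: upper} gives (\ref{eq: A}). For (\ref{eq: B}), it remains to show that $E^1M=0$ when $\gk M\le2$, and that $E^2M=0$ when $\gk M\le1$.

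Suppose that $\gk M\le2$, and let $N=E^1M$. By (\ref{eq: e3}) and Proposition \ref{prop: upper} we have $\gk N\le2$, and so $E^0N=0$. Since $E^0M=0$, the spectral sequence (\ref{eq: ss}) shows that $E^3N=E^4N=0$ and that $E^2N$ embeds in the finite-dimensional module $E^4E^2M$. Remark \ref{rem: parity} gives $\gk N\le1$, and Lemma \ref{lem: tails} then shows that $N$ is finite-dimensional. Since $E^4N=0$, we conclude that $N=0$.

Suppose now that $\gk M\le1$, and let $N=E^2M$. We know that $E^0M=E^1M=0$. Equation (\ref{eq: euler}) with $m=2$, together with Proposition \ref{prop: upper}, gives $\gk N\le1$. The spectral sequence gives $E^3N=E^4N=0$. As before, $N=0$.

By Remark \ref{rem: char}, $A$ is Auslander regular and Cohen--Macaulay. It is strongly Noetherian by Theorem \ref{thm: main}. \qed

\section{Examples}

Factor rings of strongly Noetherian algebras are strongly Noetherian, as are $\mathbb N$-filtered algebras whose associated graded rings are strongly Noetherian. Our theorems therefore apply to all factor rings and filtered deformations of the algebras above. On the other hand, the duality hypotheses cannot simply be dropped. This is shown by a known example.

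\begin{exam}
There is a Noetherian connected graded domain over $\mathbb C$, of global dimension $4$ and Gelfand--Kirillov dimension $4$, which is not strongly Noetherian.
\end{exam}
{\bf Proof.} Rogalski and Sierra \cite{RS} constructed a Noetherian Koszul domain $A$ with these dimensions which is not Artin--Schelter regular. Its graded quotient ring is a skew Laurent ring over the function field of a surface. If $A$ were strongly Noetherian, then by \cite{RZ} it would agree in large degree with the twisted homogeneous coordinate ring of a projective surface with respect to a $\sigma$-ample sheaf. Such a ring has Gelfand--Kirillov dimension $3$ or $5$ \cite{AV,Ke}, a contradiction. \qed

Thus finite global dimension, which suffices for the stably Noetherian property, does not suffice for the strong one. For Artin--Schelter regular algebras, Theorem \ref{thm: main} reduces the problem to the following well-known question, which concerns only modules over the algebra itself.

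\begin{quest}
Is every Noetherian Artin--Schelter regular algebra Auslander regular and Cohen--Macaulay?
\end{quest}

A positive answer would show that every Noetherian Artin--Schelter regular algebra is strongly Noetherian.

\end{document}
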